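# An Oka principle for the space of complex submanifolds of a Stein manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Stein manifold of dimension $n\geq2$, and let $\Psi(X)$ be the space of closed complex submanifolds of codimension $q$ in $X$. We show that $\Psi(X)$ has the weak homotopy type of the space of continuous sections of a bundle of Thom spaces over $X$. There is no restriction on $q$ or on normal bundles. We also show that the only obstruction to Runge approximation of submanifolds is topological. The main analytic step is that submanifolds of convex domains are limits of algebraic varieties.

## 1. Introduction

This paper determines the weak homotopy type of the space of all closed complex submanifolds of a given codimension in a Stein manifold.

The Oka principle began as a statement about subvarieties. Oka solved the second Cousin problem in topological terms, and Serre showed that every integral class of degree 2 on a Stein manifold is the class of a divisor [18]. In higher codimension, Forster and Ramspott obtained an Oka principle for the equations of a fixed subvariety [7]. Cornalba and Griffiths represented even rational classes by analytic cycles, which are singular in general [4]. Forstnerič proved the h-principle for holomorphic submersions to $\mathbb C^q$, $q<n$, whose fibres are smooth complete intersections [8].

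These results do not describe the space of submanifolds itself. A general submanifold is not a complete intersection, so its equations cannot be perturbed freely. Moreover, generic families with two or more real parameters acquire singular members. As far as I know, the homotopy type has not been determined for general $X$ in any codimension $q<n$.

Differential topology suggests the answer. A submanifold can be *scanned*, by recording how it looks under magnification at each point. For smooth submanifolds of an open manifold, scanning is a weak equivalence. This is a theorem of Randal-Williams [17], following McDuff [16] and Galatius and Randal-Williams [10]. Aumonier has proved a homological analogue, in a stable range, for smooth hypersurfaces in projective manifolds [2].

Our main result, Theorem 2.1, says that scanning is a weak equivalence for complex submanifolds of every Stein manifold, in every codimension. The proof compares two presheaves that agree on convex sets and have excision properties. This way of organizing an Oka principle is due to Gromov [11, 12] and Lárusson [14]; see also [19]. Section 3 establishes the excision properties, using Forstnerič's splitting lemma and his method of crossing critical levels [8].

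The main new ingredient is Theorem 4.1, on approximation of submanifolds by algebraic sets. The theorems of [5, 15] give Nash approximations, whose Zariski closures may have unwanted branches in the domain, and that of [3] assumes a proper projection. Section 5 contains a Runge theorem and the classification of submanifolds up to deformation. I do not know whether singular subvarieties satisfy a similar principle.

Throughout, $X$ is a Stein manifold of pure dimension $n\geq2$ and $1\le q\le n$. A *submanifold* is a closed complex submanifold of pure codimension $q$, possibly empty. A compact set is *Stein* if it has a basis of Stein neighbourhoods.

## 2. The scanning map is a weak equivalence

We give $\Psi(X)$ the weak topology of currents, which is metrizable. Let $P$ be a metrizable space. A *family* on an open subset of $P\times X$ is a closed subset $M$ which, near each of its points, is a graph $w=g(p,u)$ in suitable holomorphic coordinates $(u,w)\in\mathbb C^{n-q}\times\mathbb C^q$. Here $g$ is continuous, and holomorphic in $u$. Convergence of families means locally uniform convergence of such graphs, with no other points accumulating.

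Continuous maps $P\to\Psi(X)$ are the same as families on $P\times X$. Indeed, weak convergence implies convergence of supports by Lelong's inequality, and a branched cover of degree one is a graph.

Let $\mathrm{Th}_x$ be the one-point compactification of the space of complex affine subspaces of codimension $q$ in $T_xX$. It is the Thom space of the tautological quotient bundle over the Grassmannian $G_x\subset\mathrm{Th}_x$ of linear subspaces. Let $\Gamma(X)$ be the space of continuous sections of the bundle $\mathrm{Th}\to X$.

Fix an embedding $X\subset\mathbb C^s$ and a holomorphic retraction $\kappa$ of a neighbourhood onto $X$. Then $e_x(v)=\kappa(x+v)$ is a chart near $0\in T_xX$. Let $M$ be a family. For $(p,x)$ near $M$, the submanifold $e_x^{-1}(M_p)$ has a unique point nearest to $0$. Let $\sigma_M(p,x)\in\mathrm{Th}_x$ be its affine tangent space at that point. It lies in $G_x$ exactly when $x\in M_p$.

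For $U\subset X$ open, let $\Gamma_0(U)$ be the following simplicial set. A family in it over a simplex $P$ is a closed set $D\subset P\times U$ together with a germ along $D$ of a section of $\mathrm{Th}$ that meets $G$ exactly over $D$. The space $\mathrm{Th}_x\setminus G_x$ is an open cone over a compact manifold, and hence an absolute retract. Therefore every such germ, over any metrizable $P$, extends to a global section meeting $G$ only over $D$. The extension may be prescribed over a closed subset of $P$.

It follows that taking germs is a weak equivalence from the singular set of $\Gamma(U)$ to $\Gamma_0(U)$. Applied to the universal family, the extension property also gives the *scanning map* $\Psi(X)\to\Gamma(X)$, well defined up to homotopy.

**2.1. Theorem.** *The scanning map $\Psi(X)\to\Gamma(X)$ is a weak homotopy equivalence.*

We first fix some notation. For compact $K\subset X$, let $\Psi(K)$ and $\Gamma_0(K)$ be the Kan complexes of germs of families near $K$. Their homotopy groups can be computed with families over cubes. Sections of a fibre bundle have the homotopy extension property, so $\Gamma_0$ has three standard properties:

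- restriction to a deformation retract is a weak equivalence;
- a union of two compact sets gives a homotopy pullback;
- an exhaustion gives a homotopy limit.

A *disc* in a compact set $S\subset X$ is a subset $E$ which, in some holomorphic chart $(z',z'')\in\mathbb C^k\times\mathbb C^{n-k}$ with $k\geq1$, is the closed unit ball of $\mathbb R^k\times\{0\}$. The corresponding open ball must be open in $S$. Let $r:S\to[0,1]$ equal $|z'|$ on $E$ and $1$ elsewhere. We also require $S$, $\{r=1\}$ and $\{r\geq\frac12\}$ to be Stein.

We use the following Morse theory from [8, §6]; see also [9, §§3.10–3.11]. There is a smooth strictly plurisubharmonic exhaustion $\rho$ of $X$ whose critical points are nondegenerate and lie on distinct levels, and which is quadratic in a holomorphic chart at each of them. Write $X_a=\{\rho\le a\}$. Passing a local minimum adds a convex component.

At a critical point of index $k\geq1$, normalize the critical value to be $0$. In the chart, $\rho=-|z'|^2$ on $\mathbb R^k\times\{0\}$. For small $c>0$, let $E_c$ be the ball $|z'|^2\le c$ in that subspace. There are $c'\in(0,c)$ and a smooth strictly plurisubharmonic function $\tau$ on $\{\rho<3c\}$, without critical values in $(0,3c)$, such that the sets $T=\{\tau\le0\}$ and $T'=\{\tau\le2c\}$ are compact and
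$$X_{-c}\cup E_c\subset T\subset X_{-c'}\cup E_c,\qquad X_c\subset T'\subset X_{3c}.\tag{1}$$
After rescaling the chart, $E_{c'}$ is a disc in $T$, with $\{r=1\}=T\cap X_{-c'}$ and $\{r\geq\frac12\}=T\cap X_{-c'/4}$.

*Proof of Theorem 2.1.* Call $K$ *good* if $\sigma:\Psi(K)\to\Gamma_0(K)$ is a weak equivalence. By Theorem 3.5 below, $\Psi(X)$ is the homotopy limit of the $\Psi(X_a)$ over a sequence of regular values $a\to\infty$. So it suffices to show that regular sublevel sets are good.

*Points are good.* Work in the chart $e_x$. Regarding affine subspaces as submanifolds gives a map $j:\Gamma_0(\{x\})\to\Psi(\{x\})$ with $\sigma j=\mathrm{id}$. Given a family $M$, let $D=\{p:0\in M_p\}$. For $p$ near $D$, let $v_p$ be the point of $M_p$ nearest to $0$. The submanifolds
$$v_p+\lambda^{-1}(M_p-v_p),\qquad 0<\lambda\le1,$$
extend continuously to $\lambda=0$ as the affine tangent spaces. They contain $0$ only if $p\in D$. Hence they define a natural homotopy of germs from $M$ to $j\sigma(M)$.

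*Convex sets are good.* Let $K$ be convex in a chart and $x\in K$. Pulling back by contractions towards $x$ shows that $\Psi(K)\to\Psi(\{x\})$ is a weak equivalence. The same restriction is a weak equivalence for $\Gamma_0$.

*Round spheres in the real part of a chart are good.* This is clear for $S^0$. A closed spherical cap becomes a flat disc under an inversion, which extends to a holomorphic chart. Thus $S^k$ is a union of two good caps meeting in $S^{k-1}$. The corresponding square for $\Psi$ is a homotopy pullback by Theorem 3.4, and we conclude by induction.

*Regular sublevel sets are good.* By Theorem 3.3, restriction across an interval of regular values is a weak equivalence for $\Psi$, as it is for $\Gamma_0$. Local minima add good components. It remains to cross the critical level in (1), assuming that the regular sublevel sets below it are good.

Put $A=\{r\geq\frac12\}$, $B=\{r\le\frac12\}$ and $C=A\cap B$ in $T$. For $F=\Psi$ and $F=\Gamma_0$, consider the maps
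$$F(T')\longrightarrow F(X_{-c'/4})\times^h_{F(C)}F(B)\longrightarrow F(A)\times^h_{F(C)}F(B).$$
The composite factors through $F(T)$. It is a weak equivalence by Theorem 3.3, applied to $\tau$, and Theorem 3.4. On the middle terms, $\sigma$ is a weak equivalence, since $X_{-c'/4}$, $B$ and $C$ are good. A retract of a weak equivalence is a weak equivalence, so $T'$ is good. The same argument applied to $F(X_{3c})\to F(T')\to F(X_c)$ shows that $X_c$ is good. ∎

## 3. Excision and approximation for families

Here we prove the three theorems used above. We begin with two ways of describing families by maps. In both lemmas, $L\subset P\times X$ is compact with Stein fibres $L_p$, and $M$ is a family near $L$. Families of holomorphic maps are always continuous in the parameter.

**3.1. Lemma.** (a) *For $p$ near a given $p_0$, we have $M_p=\phi_p^{-1}(M_{p_0})$ on a fixed neighbourhood of $L_{p_0}$, where $\phi_p$ is a family of holomorphic maps with $\phi_{p_0}=\mathrm{id}$.*

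(b) *Suppose that families $M^j$ converge to $M$ on a neighbourhood of $L$. On a smaller neighbourhood, $M_p^j=(\phi_p^j)^{-1}(M_p)$ for large $j$, where the families of holomorphic maps $\phi^j$ converge uniformly to the identity. Moreover, $\phi^j_p=\mathrm{id}$ whenever $M_p^j=M_p$.*

*Proof.* Take small Stein neighbourhoods $U_2\Subset U_1\Subset U_0$ of $L_{p_0}$. Choose a holomorphic projection $TX\to TM_{p_0}$ over $M_{p_0}\cap U_0$. On its kernel, $(x,v)\mapsto\kappa(x+v)$ is biholomorphic near the zero section. So a nearby submanifold is given by a small section $v$ over $M_{p_0}\cap U_1$.

There is a bounded linear operator extending bounded holomorphic functions from $M_{p_0}\cap U_1$ to $U_2$. To obtain it, use Cartan's Theorem B and the open mapping theorem, and take the extension of least $L^2$ norm on an intermediate domain. If $\tilde v$ is the extension of $v$, the inverse of $x\mapsto\kappa(x+\tilde v(x))$ is the required map. This proves (a).

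For (b), use (a) to transport projections and extension operators to nearby $M_p$. Projections onto $TM_p$ form an affine space, so we can patch them by a partition of unity on $P$. This defines sections $v_p^j$ tending to zero. The extensions of $v_p^j$ also form an affine space, so we can patch them over a finer cover and finish as before. ∎

**3.2. Lemma.** *There are an open subset $Y$ of a Euclidean space, a submanifold $Z\subset Y$, and a family of holomorphic maps $F_p$ into $Y$, defined near $L$ and transverse to $Z$, such that $M=F^{-1}(Z)$.*

*Proof.* By Lemma 3.1(a), locally in $p$ there are generators of the ideal of $M_p$ that depend continuously on $p$. Multiply them by a partition of unity and list them all. We obtain a family of maps $f_p$ into $\mathbb C^\nu$ whose components generate the ideal of $M_p$.

Next choose a family of holomorphic bundle maps $\Lambda_p:\mathbb C^\nu\to TX$ such that $e=df\circ\Lambda$ satisfies $|ev-v|<|v|/4$ for all nonzero $v\in\operatorname{im}df$ along $M\cap L$. For a single $p$, Theorem B even gives $ev=v$. The condition is open in $p$ and convex in $\Lambda$, so a partition of unity gives the family.

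Let $\mathcal E$ be the open set of matrices with $q$ eigenvalues inside the circle $|\lambda-1|=\frac12$ and the others outside it. Let $\Pi(e)$ be the Riesz projection for this circle. Along $M\cap L$ we have $e\in\mathcal E$ and $\operatorname{im}\Pi(e)=\operatorname{im}df$. Hence $F=(f,e)$ is transverse there to
$$\hat Z=\{(v,e)\in\mathbb C^\nu\times\mathcal E:\Pi(e)v=0\},$$
which has codimension $q$. On some neighbourhood of $M\cap L$, we therefore have $e\in\mathcal E$ and $F^{-1}(\hat Z)=M$.

Choose $\epsilon>0$ so that this neighbourhood contains $L\cap\{|f|\le\epsilon\}$. Let $Z=\hat Z\cap\{|v|<\epsilon\}$, and let $Y$ be the complement of the closed set $\overline Z\setminus Z$. ∎

Let $K\subset K'$ be compact sets, $P$ a cube and $Q\subset P$ a subpolyhedron. Consider a family $M$ near $P\times K$, with an extension over $Q$ to a neighbourhood of $K'$. We call $K\subset K'$ a *Runge pair* if, for all such data, there is a family $N$ near $P\times K'$ such that:

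- $N$ equals the given extension over $Q$;
- $N_p=\phi_p^{-1}(M_p)$ near $K$, where the holomorphic maps $\phi_p$ are the identity for $p\in Q$, and their 1-jets on $K$ are as close to those of the identity as we wish.

We call it a *homotopy Runge pair* if this holds whenever $Q$ is a retract of $P$.

Both properties are transitive. The maps $\kappa((1-t)x+t\phi_p(x))$ give a homotopy from $M$ to $N$ near $K$, relative to $Q$. Hence $\Psi(K')\to\Psi(K)$ is a weak equivalence for every Runge pair.

In verifying either property, we may assume that $M$ is defined near $(P\times K)\cup(Q\times K')$. Indeed, we can precompose with a map $P\to P$, close to the identity, that retracts a neighbourhood of $Q$ onto $Q$, and apply Lemma 3.1(b).

**3.3. Theorem.** *Let $\varphi$ be a smooth strictly plurisubharmonic function on an open subset of $X$. Suppose that $\{\varphi\le b\}$ is compact and that $\varphi$ has no critical values in $(a,b]$. Then $\{\varphi\le a\}\subset\{\varphi\le b\}$ is a Runge pair.*

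*Proof.* A family near $\{\varphi\le a\}$ is defined near a slightly larger sublevel set, so we may assume that $a$ is regular. By [9, Lemma 5.10.3], the inclusion is then a finite composition of inclusions $A\subset A\cup B$, where $B$ and $C=A\cap B$ are convex in one chart and $(A,B)$ is a Cartan pair. The latter means that $A$, $B$, $C$ and $A\cup B$ are Stein, and that $A\setminus B$ and $B\setminus A$ have disjoint closures. It suffices to treat one such inclusion.

Theorem 4.3 below gives families $N^j$ on a fixed neighbourhood of $P\times B$ that equal $M$ over $Q$ and converge to $M$ near $P\times C$. By Lemma 3.1(b), $M_p=(\gamma_p^j)^{-1}(N_p^j)$ on a fixed neighbourhood of $C$. Here $\gamma^j\to\mathrm{id}$, and $\gamma^j=\mathrm{id}$ over $Q$.

Now apply Forstnerič's splitting lemma [8, Theorem 4.1; 9, Theorem 9.7.1]. For a holomorphic map $\gamma$ close to the identity on a fixed neighbourhood of $C$, it gives injective holomorphic maps $\alpha$ and $\beta$ on fixed neighbourhoods of $A$ and $B$, with $\gamma\circ\alpha=\beta$ near $C$. They depend continuously on $\gamma$ and are the identity when $\gamma$ is.

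For large $j$, the families $(\alpha_p^j)^{-1}(M_p)$ and $(\beta_p^j)^{-1}(N_p^j)$ agree near $C$. Together they form the required family. ∎

**3.4. Theorem.** *Let $E$ be a disc in $S$. Then $\{r=1\}\subset S$ is a homotopy Runge pair, and*
$$\Psi(S)\longrightarrow\Psi(\{r\le\tfrac12\})\times^h_{\Psi(\{r=\frac12\})}\Psi(\{r\geq\tfrac12\})$$
*is a weak equivalence.*

*Proof.* Let $Q_-$ and $Q_+$ be retracts of a cube $P$, and let $r_0\in\{\frac12,1\}$. Put
$$L_0=(Q_-\times[0,r_0])\cup(P\times\{r_0\})\cup(Q_+\times[r_0,1]),$$
and let $L$ be its preimage in $P\times S$ under $\mathrm{id}\times r$. Let $M$ be a family near $L$. We claim that there is a family $N$ near $P\times S$ that equals $M$ over $Q_-\cap Q_+$, and whose germ along $L$ is homotopic to $M$ relative to $Q_-\cap Q_+$. If $r_0=1$, we claim moreover that $N$ can approximate $M$ on a fixed neighbourhood of $P\times\{r=1\}$.

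The case $r_0=1$, $Q_+=P$, gives the first assertion by Lemma 3.1(b). For the second, take $r_0=\frac12$ and $P=P'\times[0,1]$. Let $Q_-$ and $Q_+$ be the unions of $\partial P'\times[0,1]$ with the bottom and the top, respectively. After collapsing collars, a relative homotopy class of the map in question is a family near $L$, independent of the last parameter over $\partial P'$. The claim deforms it to a family near $P\times S$. Contracting $[0,1]$ then deforms it into $\Psi(S)$.

To prove the claim, write $M=F^{-1}(Z)$ as in Lemma 3.2, on a compact neighbourhood $\mathcal W$ of $L$. Call a complex 1-jet *admissible* if its value lies in $Y$ and it is transverse to $Z$. This condition is open and invariant under changes of coordinates in the source. So there is $\delta>0$ such that every jet within $\delta$ of a jet of $F$ on $\mathcal W$ is admissible. Using a fine partition of unity on $P$, approximate $F$ to within $\delta/3$ by a family $F'$ that is smooth in $p$.

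There is a continuous map $\pi:P\times[0,1]\to P$, smooth in $r$, with the following properties:

- $(\pi(p,r(x)),x)$ lies in the interior of $\mathcal W$ for all $(p,x)\in P\times S$;
- $\pi(p,r)=p$ near $L_0$;
- $\partial_r\pi=0$ near $r=0$ and $r=1$.

For $r\le r_0$, take $\pi=p+a(p)b(r)(\varpi(p)-p)$, where $\varpi$ is a retraction onto $Q_-$. Here $a$ and $b$ are cutoff functions that vanish near $Q_-$ and $r_0$, respectively, and equal $1$ outside small neighbourhoods of them. Proceed likewise for $r\geq r_0$.

Substituting $\pi$ into $F'$ could destroy transversality. We prevent this by a corrugation, in the manner of [11]. Choose a smooth function $\beta(p,r)\in[0,1]$ that equals $1$ on the support of $\partial_r\pi$ and vanishes near $L_0$ and near $r=0,1$. Put
$$\theta(t)=\tfrac12\sin2t-i\cos t,\qquad \gamma(p,r)=r+\epsilon\beta(p,r)\theta(\omega r).$$
The derivative $\theta'(t)=\cos2t+i\sin t$ avoids $(-\infty,0]$. Hence, for small $\epsilon>0$,
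$$|\partial_r\gamma|\geq c_0(1+\epsilon\omega\beta),$$
where $c_0>0$ is independent of $\omega>0$. For real $z'$ with $r=|z'|\le1$ and small $z''$, define
$$u_p(z',z'')=F'\Big(\pi(p,r);\ \frac{\gamma(p,r)}r\,z',\ z''\Big).$$
Near $\{r=1\}$, put $u_p=F'(\pi(p,1);\cdot)$. The two definitions agree near $\partial E$.

Complexifying the derivatives in $z'$ gives a field of complex 1-jets along $S$. In complexified polar coordinates, the substitution $r\mapsto\gamma$ has invertible differential. After that change of coordinates, the jet of $u_p$ differs from a jet of $F'$ only by the radial term
$$\partial_pF'\cdot\partial_r\pi/\partial_r\gamma.$$
For fixed $\epsilon$, this tends uniformly to zero as $\omega\to\infty$. So for large $\omega$ all the jets of $u_p$ are admissible.

Now apply the usual Mergelyan argument [6]. Extend $u_p$ slightly beyond $|z'|=1$, cut it off there, and convolve in $z'$ with concentrating Gaussians. The resulting holomorphic maps converge to $u_p$ with their 1-jets on $E$. They converge uniformly on a fixed neighbourhood of $\partial E$, since $u_p$ is holomorphic there.

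On a thin Stein neighbourhood of $S$, patch these maps with the holomorphic map $u_p$ near $\{r=1\}$. Use a cutoff function whose differential is supported in that neighbourhood of $\partial E$. The $\bar\partial$-error tends to zero, and we remove it by a bounded linear solution operator. All of this is continuous and uniform in $p$. We obtain holomorphic maps $\hat u_p$ near $S$ with admissible jets, which on $L$ are within $\delta$ of those of $F$.

Finally, replace $\hat u$ by $\chi F+(1-\chi)\hat u$, where $\chi(p)$ equals $1$ on $Q_-\cap Q_+$ and is supported close to it. Let $N=\hat u^{-1}(Z)$. Linear interpolation between $\hat u$ and $F$ gives the homotopy along $L$. If $r_0=1$, then $u=F'$ on a fixed neighbourhood of $P\times\{r=1\}$, which gives the approximation. ∎

**3.5. Theorem.** *If $a<b$ are regular values of $\rho$, then $X_a\subset X_b$ is a homotopy Runge pair. If $K_j=X_{a_j}$ for regular values $a_j\nearrow\infty$, then $\Psi(X)\to\operatorname{holim}\Psi(K_j)$ is a weak equivalence.*

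*Proof.* Intervals of regular values are covered by Theorem 3.3. On the new component at a local minimum, pull back the given family by a retraction $P\to Q$.

In the situation of (1), start on $X_{-c}$. Extend to $X_{-c'}$ by Theorem 3.3, from $T\cap X_{-c'}$ to $T$ by Theorem 3.4, and from $T$ to $T'$ by Theorem 3.3. Then restrict to $X_c$ and extend to $X_{3c}$. Each step approximates on $X_{-c}$. Since $c$ may be arbitrarily small, the first assertion follows.

A family in the homotopy limit over a cube $P$ consists of families $M^j$ near $P\times[j,j+1]\times K_j$, $j\geq1$, whose ends match. Suppose that over $\partial P$ they all come from one family on $\partial P\times X$.

We construct families $N^j$ near $P\times[1,j+1]\times K_j$, starting with $N^1=M^1$. The family $N^j$ extends to a neighbourhood of $K_{j+1}$ over the retract
$$(P\times\{j+1\})\cup(\partial P\times[1,j+1]).$$
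Apply the first assertion, and append $M^{j+1}$ to obtain $N^{j+1}$. Over $[1,j+1]$ we have $N^{j+1}=\phi_j^{-1}(N^j)$ near $K_j$, and $\phi_j$ is the identity over the retract.

Choose the $\phi_j$ successively close enough to the identity. Since $K_j$ lies in the interior of $K_{j+1}$, the compositions $\Phi_j=\phi_j\circ\phi_{j+1}\circ\cdots$ converge near $K_j$ to maps close to the identity. The families $\Phi_j^{-1}(N^j)$ fit together to a family $N$ on $P\times[1,\infty)\times X$.

Over $[j,j+1]$ we have $N=\Phi_j^{-1}(M^j)$ near $K_j$. The maps $\kappa((1-t)x+t\Phi_j(x))$ give matching homotopies from the $M^j$ to $N$, relative to $\partial P$. Contracting $[1,\infty)$ now deforms $N$ into $\Psi(X)$. ∎

## 4. Submanifolds of convex sets as limits of algebraic varieties

It remains to prove the approximation theorem on convex sets. Of the preceding results, only Lemmas 3.1 and 3.2 are used here. We first approximate by algebraic sets and then move their singularities away.

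**4.1. Theorem.** *Let $L\subset\mathbb C^m$ be compact and polynomially convex. Let $M_t$, $t\in[0,1]$, be a family near $L$ with $M_0$ empty. Then there are algebraic subsets of $\mathbb C^m$ of pure codimension $q$ whose intersections with a fixed neighbourhood of $L$ are submanifolds converging to $M_1$.*

It would not suffice to move algebraic sets by the maps of Lemma 3.1, since each step would lose part of the domain. Instead we deform the equations while preserving enough of the relations between them. Composing deformations that are trivial along different hypersurfaces follows Gromov's localization of sprays [12, §3.5].

*Proof.* Choose Stein Runge neighbourhoods $\Omega\Subset\Omega'$ of $L$, with the family defined near the compact set $\overline{\Omega'}$. Call a submanifold of $\Omega$ *approximable* if it is a limit of algebraic sets, in the above sense, near every compact subset of $\Omega$. The set of $t$ for which $M_t\cap\Omega$ is approximable is closed and contains $0$. We show that it is open.

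Let $M=M_t$ be approximable in $\Omega$. Let $f$ be a column of $\nu>q$ generators of its ideal on $\Omega'$. For a holomorphic $(\nu-q)\times\nu$ matrix $R$ with $Rf=0$ and a constant $\nu\times(\nu-q)$ matrix $W$, put
$$h=\det(RW),\qquad J=W\operatorname{adj}(RW).$$
Then $RJ=hI$, and so $R(hI-JR)=0$.

Locally, at most $q$ of the components of $f$ generate the ideal. By Cartan's Theorem A, the values of global relations therefore span a space of dimension at least $\nu-q$ at every point. A generic choice of $(R,W)$ makes $h$ nonzero on any given finite set.

After shrinking $\Omega'$, we can thus choose pairs $(R_i,W_i)$, $1\le i\le l$, such that the $h_i$ have no common zero, and none of them vanishes on a nonempty open subset of $\Omega'$ or of $M$. Write $\sum a_ih_i^2=1$. For $w\in\mathbb C^m$ small, define
$$\phi_0(z,w)=z,\qquad \phi_i=\phi_{i-1}+h_i(\phi_{i-1})^2a_i(z)\,w.$$
Then $\partial_w\phi_l(z,0)=I$. By the implicit function theorem, every holomorphic map close to the identity near $\overline\Omega$ equals $\phi_l(z,w(z))$ for a small holomorphic $w$.

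By Lemma 3.1(a), it now suffices to prove the following for one of the pairs $(R,W)$. Let $\phi$ be close to the identity near $\overline\Omega$, and suppose that $\phi^{-1}(M)$ is approximable. If $\phi'=\phi+(h\circ\phi)^2w$ with $w$ small, then $N=\phi'^{-1}(M)$ is approximable.

From now on, let $f,R,h,J$ denote the pullbacks by $\phi$, and let $f',R'$ be the pullbacks by $\phi'$. Taylor's formula gives $f'=f+h^2u$ and $R'=R+h^2S$, with $u$ and $S$ holomorphic and small. The matrix $H=I+hJS$ is invertible on $\Omega$, and $RH=R'$.

Hence $g=Hf'$ generates the ideal of $N$ and satisfies $Rg=0$. We have $g-f=h\xi$, where $\xi=hu+JSf'$. Thus $R\xi=0$ and
$$g=f+(hI-JR)\xi.\tag{2}$$

Let $K\subset\Omega$ be compact and polynomially convex. We next find polynomial pairs $(f_j,R_j)$ converging to $(f,R)$ near $K$, with $R_jf_j=0$.

Take algebraic sets $V_j$ converging to $\phi^{-1}(M)$ near $K$. By Lemma 3.1(b), there are maps $\theta_j\to\mathrm{id}$ such that $f\circ\theta_j$ generates the ideal of $V_j$ on a fixed Stein Runge neighbourhood of $K$. Polynomials vanishing on $V_j$ are dense in that ideal. By the open mapping theorem, we can choose polynomial vectors
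$$f_j=(I+E_j)(f\circ\theta_j),\qquad E_j\to0.$$
The rows of $(R\circ\theta_j)(I+E_j)^{-1}$ are holomorphic relations for $f_j$. By flatness and Theorem B, they are holomorphic combinations of polynomial relations. Approximating the coefficients by polynomials gives $R_j$.

Form $h_j$ and $J_j$ from $R_j$ and $W$, take polynomial vectors $\xi_j\to\xi$, and put
$$g_j=f_j+(h_jI-J_jR_j)\xi_j.$$
Then $R_jg_j=0$, and $g_j\to g$ near $K$ by (2). We claim that the zero sets of the $g_j$ are submanifolds converging to $N$ there.

Near a point outside $N$, they are eventually empty. Near a point of $N$, choose $q$ components of $g$ with independent differentials, defining $N$ as a connected graph in a small polydisc. For large $j$, the same components of $g_j$ define connected graphs $N_j\to N$. We must show that all of $g_j$ vanishes on $N_j$.

The pullback of the original function $h$ by $\phi'$ is divisible by our present $h$, and it vanishes on no open subset of $N$. So there is $b\in N$ in the polydisc with $h(b)\neq0$. Then $\ker R(b)$ has dimension $q$ and equals the image of $dg(b)$.

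The chosen $q$ coordinates are therefore injective on $\ker R(b)$. They remain injective on $\ker R_j$ near $b$ for large $j$. Since $R_jg_j=0$, the vector $g_j$ vanishes on $N_j$ near $b$, and hence on all of $N_j$. This proves the claim. Discarding the components of $\{g_j=0\}$ of other codimensions completes the proof. ∎

Pulling back by contractions towards a point outside the submanifold, we see that every submanifold of a convex domain is a locally uniform limit of algebraic sets.

The next lemma is a parametric version of [8, Lemma 3.4]. The bracket identity in its proof is that of Kaliman and Kutzschebauch [13].

**4.2. Lemma.** *Let $\Sigma\subset\mathbb C^k_p\times\mathbb C^n_z$ be an algebraic set contained in $\{g_1=g_2=0\}$, where the forms of top degree in $z$ of the polynomials $g_1,g_2$ are independent of $p$ and coprime. Let $L$ be a polynomially convex compact set, disjoint from $\Sigma$ and mapped into itself by $\delta_\lambda(p,z)=(p,\lambda z)$ for $0<\lambda\le1$. Then each $\delta_\lambda$ is a uniform limit on $L$ of holomorphic automorphisms that preserve $p$ and fix $\Sigma$.*

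*Proof.* The fibres of $\Sigma$ have codimension at least 2. Fix $(p,z)\notin\Sigma$. For generic $v\in\mathbb C^n$, the line $z+\mathbb Cv$ misses $\Sigma_p$. Also, $g_1$ has constant leading coefficient in the direction $v$, so the projection of $\Sigma$ along $v$ is a closed algebraic set. Hence there is a polynomial $h_v$ vanishing on $\Sigma$, with $\partial_vh_v=0$ and $h_v(p,z)\neq0$.

Take two independent such directions $v,w$, and a linear form $\ell$ with $\ell(v)=1$ and $\ell(w)=0$. For polynomials $a\in h_v\ker\partial_v$ and $b\in h_w\ker\partial_w$,
$$[a\partial_v,\ell b\partial_w]-[\ell a\partial_v,b\partial_w]=ab\,\partial_w.$$
The four fields on the left are complete, preserve $p$, and vanish on $\Sigma$. The products $ab$ span the ideal generated by $h_vh_w$.

Thus the Lie algebra generated by such complete fields contains a $\mathbb C[p,z]$-module that spans all $z$-directions outside $\Sigma$. By Theorem B and the Oka–Weil theorem, $-\sum z_i\partial_{z_i}$ is a limit of its elements near $L$. The flow of a Lie combination of complete fields is approximated, on compact sets where it exists, by compositions of their flows [1; 9, §4.8]. The lemma follows. ∎

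**4.3. Theorem.** *Let $C\subset B$ be nonempty compact convex subsets of $\mathbb C^n$, and let $Q$ be a closed subset of a cube $P$. Let $M$ be a family near $(P\times C)\cup(Q\times B)$. Then there are families on a fixed neighbourhood of $P\times B$ that equal $M$ over $Q$ and converge to $M$ on a fixed neighbourhood of $P\times C$.*

*Proof.* Assume that $0\in C$ and $P=[-1,1]^k\subset\mathbb C^k$. Choose compact convex neighbourhoods $C'\subset B'$ of $C$ and $B$, and a compact neighbourhood $Q'$ of $Q$ in $P$, such that $M$ is defined near
$$L=(P\times C')\cup(Q'\times B').$$
This set has convex fibres over a subset of $\mathbb R^k$, so it is polynomially convex.

Write $M=F^{-1}(Z)$ by Lemma 3.2. Using a partition of unity and the theorems of Oka–Weil and Weierstrass, approximate $F$ near $L$ in $P\times\mathbb C^n$ by a polynomial map of $(p,z)$. We may thereby replace $M$ by a submanifold $\mathcal M$ of a neighbourhood of $L$ in $\mathbb C^{k+n}$, transverse to the fibres $p=\text{const}$.

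Contract $L$ into itself, first in $z$ and then in all the variables. Then translate the resulting tiny set off $\mathcal M$. Pulling back by these affine maps joins $\mathcal M$ to the empty set. By Theorem 4.1, we may approximate $\mathcal M$ by an algebraic set $V$ of pure codimension $q$. We now perturb $V$ to meet the hypothesis of Lemma 4.2.

If $q=1$, let $g$ be a reduced equation of $V$. Replace it by $g_1=g+\epsilon(z_1^d+z_2^d)$ with $d>\deg g+1$, and put $g_2=\partial g_1/\partial z_1$. Let $M'=\{g_1=0\}$, and let $\Sigma$ be its subset where $\partial_zg_1=0$.

If $q\geq2$, the ideal of top-degree forms of the ideal of $V$ has height at least 2. So there are polynomials $u_1,u_2$ vanishing on $V$ with coprime top forms. Choose a plane, spanned by $e_1$ and $e_2$, that meets the common zero set of these forms at most in $0$. Put
$$\Phi(p,z)=(p,z)+\epsilon(z_1^2e_1+z_2^2e_2),\qquad g_i=u_i\circ\Phi.$$
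The top forms of the $g_i$ in $z$ are independent of $p$. They vanish together only where $z_1=z_2=0$, so they are coprime. Let $M'=\Phi^{-1}(V)$. Let $\Sigma$ be its algebraic subset where $\Phi(p,\cdot)$ meets the singular locus of $V$ or fails to be transverse to $V$.

In both cases, $M'$ is a family outside $\Sigma$. For small $\epsilon\neq0$, it is close to $M$ near $L$, and $\Sigma\cap L=\varnothing$.

Choose $\lambda$ with $\lambda B'\subset C'$. Let $\Theta$ approximate $\delta_\lambda$ as in Lemma 4.2, and put $\psi_p(z)=\Theta_p^{-1}(\lambda z)$. Then $\psi_p(B')$ misses $\Sigma_p$, and $\psi$ is close to the identity on any given compact subset of the interior of $L$ in $P\times\mathbb C^n$. Thus $N_p=\psi_p^{-1}(M'_p)$ is a family on $P\times\operatorname{int}B'$ that approximates $M$ on such a subset.

For $p$ in a fixed neighbourhood of $Q$, Lemma 3.1(b) gives maps $\phi_p$, close to the identity on a fixed neighbourhood of $B$, with $M_p=\phi_p^{-1}(N_p)$. Pull $N_p$ back by $\mathrm{id}+\chi(p)(\phi_p-\mathrm{id})$, where $\chi$ is a cutoff function equal to $1$ on $Q$. ∎

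## 5. Runge approximation and deformation classes

The proof of Theorem 2.1 also determines which locally defined submanifolds are limits of global ones.

**5.1. Theorem.** *Let $K\subset X$ be compact and $\mathcal O(X)$-convex, and let $M$ be a submanifold of a neighbourhood of $K$. Then $M$ is a limit, near $K$, of submanifolds of $X$ if and only if the germ along $K$ of its scan extends to a continuous section of $\mathrm{Th}$ over $X$.*

*Proof.* Necessity follows from Lemma 3.1 and the homotopy extension property.

Conversely, suppose that the scan agrees with a global section on a neighbourhood $U$ of $K$. We can choose $\rho$ and a regular value $a$ with $K\subset\operatorname{int}X_a$ and $X_a\subset U$. By Theorem 2.1, the section is homotopic to the scan of some $M_0\in\Psi(X)$. Since $X_a$ is good, a family over $[0,1]$ joins $M_0$ to $M$ near $X_a$.

Apply the homotopy Runge property, with $Q=\{0\}$, to successive sublevel sets, and pass to the limit as in Theorem 3.5. The endpoint of the resulting global family approximates $M$ on $X_a$. ∎

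In low degrees, the homotopy groups of $\Psi(X)$ depend only on the homotopy type of $X$. Let $MU(q)$ be the Thom space of the universal complex vector bundle of rank $q$.

**5.2. Theorem.** *The Pontryagin–Thom map $\Psi(X)\to\operatorname{Map}(X,MU(q))$ is $(n+1)$-connected. In particular, if $n\le2q+1$, two submanifolds can be joined by a continuous family of submanifolds if and only if they have the same class in $H^{2q}(X,\mathbb Z)$.*

*Proof.* The map $G_x\to BU(q)$ is $(2n-2q+1)$-connected, so $\mathrm{Th}_x\to MU(q)$ is $(2n+1)$-connected. Since $X$ has the homotopy type of a complex of dimension at most $n$, the induced map $\Gamma(X)\to\operatorname{Map}(X,MU(q))$ is $(n+1)$-connected. Now apply Theorem 2.1. The last assertion holds because the Thom class $MU(q)\to K(\mathbb Z,2q)$ is $(2q+2)$-connected. ∎
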